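\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\Loc}{\mathrm{Loc}}
\newcommand{\sfl}{\mathrm{sf}}
\newcommand{\off}{\mathrm{off}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
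\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{On the Gaiotto--Moore--Neitzke conjecture\\ for the Hitchin metric}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the Hitchin metric, in any rank and far out over the locus of smooth spectral curves, is given by the integral equation of Gaiotto--Moore--Neitzke, with the BPS indices of spectral networks as coefficients. We deduce the exact rate at which it approaches the semiflat metric.
\end{abstract}

\section{Introduction}
Fix a compact Riemann surface $C$ of genus $g_C\geq 2$, and let $\cM$ be the moduli space of stable Higgs bundles $(E,\Phi)$ of rank $K\geq2$ and degree $0$ on $C$. Each point $m\in\cM$ has a harmonic metric \cite{Hit1,Sim}. If $D$ is its Chern connection, then
\[
\nabla_\zeta(m)=\zeta^{-1}\Phi+D+\zeta\Phi^\dagger
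\]
is flat for every $\zeta\in\bC^*$. Pulling back the Atiyah--Bott--Goldman form by $m\mapsto\nabla_\zeta(m)$, we get 2-forms $\varpi(\zeta)$ on $\cM$. They encode Hitchin's hyperk\"ahler metric $g_H$. This description passes through a nonlinear PDE and gives no formula for $g_H$.

Gaiotto--Moore--Neitzke \cite{GMN1,GMN2} conjectured a formula; see \cite{Nei} for a mathematical account. Its coefficients are the BPS indices, which in higher rank are defined by spectral networks \cite{GMN3}. Following Kuwagaki \cite{Kuw}, who studied their generic existence, we also call spectral networks \emph{Stokes graphs}.

We recall the formula. Let $\cB$ be the set of points $b$ of the Hitchin base whose spectral curve $L=L_b\subset T^*C$ is smooth. Let $\lambda$ be the Liouville form, and put $Z(\gamma)=\int_\gamma\lambda$ for $\gamma\in\Gamma=H_1(L,\bZ)$. The Stokes graph at an angle $\theta$ defines a non-abelianization map $N_\theta$, which sends rank $1$ local systems on $L$ to rank $K$ local systems on $C$. A priori it is a formal series in the rank $1$ holonomies $X_\gamma$. When $\theta$ increases past an angle $\psi$, the coordinates $X_\gamma$ are expected to jump by
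\begin{equation}\label{eq:K}
X_\gamma\longmapsto X_\gamma\prod_{\arg Z(\mu)=\psi}\bigl(1-\sigma(\mu)X_\mu\bigr)^{-\Omega(\mu)\langle\gamma,\mu\rangle}.
\end{equation}
Here $\langle\ ,\ \rangle$ is the intersection form and $\sigma\colon\Gamma\to\{\pm1\}$ is a quadratic refinement. This formula defines the \emph{BPS indices} $\Omega(\mu)$. For $\tau\in H^1(L,\bR)/2\pi H^1(L,\bZ)$, put
\[
X^{\sfl}_\gamma(\zeta)=\exp\bigl(-\zeta^{-1}Z(\gamma)-i\tau(\gamma)-\zeta\overline{Z(\gamma)}\bigr).
\]
The Gaiotto--Moore--Neitzke equation is
\begin{equation}\label{eq:GMN}
X_\gamma(\zeta)=X_\gamma^{\sfl}(\zeta)\exp\Bigl(-\sum_{\mu}\frac{\Omega(\mu)\langle\gamma,\mu\rangle}{4\pi i}\int_{Z(\mu)\bR_{>0}}\frac{d\zeta'}{\zeta'}\frac{\zeta'+\zeta}{\zeta'-\zeta}\log\bigl(1-\sigma(\mu)X_\mu(\zeta')\bigr)\Bigr).
\end{equation}
The conjecture says that, when the Higgs field is large, the solution of \eqref{eq:GMN} gives Darboux coordinates for $\varpi(\zeta)$.

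We prove this conjecture. We first show that its ingredients are well defined. The series $N_\theta$ converge, their jumps have the form \eqref{eq:K}, and the indices satisfy the support property and an exponential bound (Theorems~\ref{thm:canonical} and~\ref{thm:network}). Stokes graphs are drawn only for curves with simple branch points, but we define $N_\theta$ and its jumps for every $b\in\cB$. If $b$ lies on a wall of marginal stability, \eqref{eq:K} and \eqref{eq:GMN} are to be read in their general forms \eqref{eq:jump} and \eqref{eq:fixed}.

Here is the main theorem. We write $Rb$ for the spectral curve of $R\Phi$, where $\Phi$ has spectral curve $b$.

\begin{theorem}\label{thm:main}
For every compact $U\subset\cB$ there is $R_0$ such that the following hold over all points $Rb$ with $b\in U$ and $R\geq R_0$.
\begin{enumerate}
\item For every $\tau$, the iteration of \eqref{eq:GMN} starting from $X^{\sfl}$ converges to a solution $X(\zeta)$.
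\item There is a fiber-preserving diffeomorphism $m\mapsto(Rb,\tau(m))$ such that $\nabla_\zeta(m)\cong N_{\arg\zeta}(X(\zeta))$ for all $\zeta\in\bC^*$.
\item We have $\varpi(\zeta)=\frac12\langle d\log X(\zeta),d\log X(\zeta)\rangle$, where the BPS indices are held fixed in the differentiation.
\end{enumerate}
Thus the metric constructed by Gaiotto--Moore--Neitzke is the Hitchin metric.
\end{theorem}

Dropping the integrals in \eqref{eq:GMN} gives the semiflat metric $g_{\sfl}$. The best known prediction of the conjecture is that the lightest BPS state governs $g_H-g_{\sfl}$. Put $M(b)=\min\{|Z_b(\mu)| : \Omega(\mu)\neq0\}$.

\begin{theorem}\label{thm:rate}
For every $b\in\cB$ we have $0<M(b)<\infty$. As $R\to\infty$, the supremum of $|g_H-g_{\sfl}|_{g_{\sfl}}$ on the fiber over $Rb$ lies between two positive multiples of $R^{-1/2}e^{-2RM(b)}$.
\end{theorem}

There are two difficulties. First, the walls can be dense in $C$ and the BPS rays dense in the $\zeta$-plane, so there may be no Stokes region in which to do WKB analysis. (See \cite{KT} for dense networks in rank $3$.) Second, one has to control $\nabla_\zeta$ for all $\zeta$ at once. The proof rests on the following points.
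\begin{enumerate}
\item Almost abelian connections: Away from the turning points, we consider flat connections that are close to abelian ones. Their deformation theory reduces to a transport equation, with bounds independent of the large parameter.
\item Rigidity at turning points: Trivial monodromy around a turning point determines such a connection there. This replaces the local analysis of $\nabla_\zeta$.
\item Factorization: The first two points give finitely many holomorphic charts of the character variety, one for each arc of angles. We obtain all the $N_\theta$ by factorizing their transition maps.
\item Liouville's theorem: The connection $\nabla_\zeta$ stays in these charts for all $\zeta$, with bounded error. Boundedness forces the exact equation.
\end{enumerate}

\begin{remark}
The closest earlier results known to us are the following. Mazzeo--Swoboda--Weiss--Witt \cite{MSWW} proved polynomial decay of $g_H-g_{\sfl}$ in rank $2$. Dumas--Neitzke \cite{DN} proved exponential decay along the rank $2$ Hitchin section, at a rate given by the shortest saddle connection. Fredrickson \cite{Fre} and Mochizuki \cite{Moc} proved exponential decay in any rank, without the predicted exponent. For the four-punctured sphere see \cite{FMSW}, and for the Ooguri--Vafa space see \cite{Tul}. For rank $2$ with punctures, \cite{GMN2} derives \eqref{eq:GMN} from the WKB asymptotics of Fock--Goncharov coordinates, and our fourth point follows that plan. Iterative solutions of the equation for given indices are studied in \cite{GMN1,FGS}. Our only input on large solutions of Hitchin's equation is a theorem of Mochizuki--Szab\'o \cite{MS}.
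\end{remark}

\begin{remark}
Several ideas come from elsewhere. The use of single-valuedness at a turning point goes back to Voros \cite{Vor}. Walls are treated as solutions of a Maurer--Cartan equation in \cite{CLM}. The support property, and the relation between wall-crossing data and gluings of domains in a torus, are due to Kontsevich--Soibelman \cite{KS1,KS2}. The construction of Stokes graphs by induction on mass is from \cite{GMN3,Kuw}. For a Floer-theoretic approach to non-abelianization, see \cite{CN}.
\end{remark}

\begin{remark}
In contrast to \cite{Kuw}, our Higgs fields have no poles. We do not treat punctures or small $R$. We neither prove nor use the integrality of $\Omega(\mu)$.
\end{remark}

\section{Setup}
\subsection{Higgs bundles and local systems}
We use the following standard facts \cite{Hit1,Hit2,Sim}. For $b\in\cB$, the covering $\pi\colon L\to C$ has degree $K$, and $L$ is connected of genus $1+K^2(g_C-1)$. The fiber of $\cM$ over $b$ is a component of the Picard variety of $L$. We regard $Z=Z_b$ as an element of $H^1(L,\bC)$. Its differential maps $T_b\cB$ isomorphically onto $H^{1,0}(L)$. For $t\in\bC^*$ we identify $L_{tb}$ with $L_b$, so that $Z_{tb}=tZ_b$.

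We write $\langle x,x'\rangle=\int_Lx\wedge x'$ on $H^1(L,\bC)$, and define $\mu^\vee\in H^1(L,\bZ)$ by $\mu^\vee(\gamma)=\langle\gamma,\mu\rangle$. We fix norms with $|x(\mu)|\leq|x|\,\|\mu\|$.

Let $\Loc$ be the space of rank $K$ local systems on $C$ with only scalar endomorphisms. It is a complex manifold, possibly non-Hausdorff. Its tangent space $H^1(C,\End V)$ at $V$ has dimension
\begin{equation}\label{eq:dim}
2+K^2(2g_C-2)=\dim H^1(L,\bC),
\end{equation}
and carries the symplectic form $\omega_{\Loc}(\omega,\omega')=\int_C\tr(\omega\wedge\omega')$. Its pullback by $\nabla_\zeta$ is
\[
\varpi(\zeta)=\zeta^{-1}\varpi_{-1}+\varpi_0+\zeta\varpi_1 .
\]
Up to universal constants, $\varpi_{-1}$ is the holomorphic symplectic form of $\cM$, $\varpi_1$ is its conjugate, and $\varpi_0$ is the K\"ahler form of $g_H$. These forms determine $g_H$ algebraically.

\subsection{Abelian local systems}
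Let $\bT$ be the set of rank $1$ local systems on $L$ minus the ramification points which have holonomy $(-1)^{k-1}$ around each point of ramification index $k$. We choose a unitary element $\kappa\in\bT$ and identify
\[
\bT=H^1(L,\bC)/2\pi iH^1(L,\bZ).
\]
The point $x$ is the product of $\kappa$ and the local system on $L$ with holonomies $X_\gamma=e^{-x(\gamma)}$.

\begin{theorem}[Mochizuki--Szab\'o \cite{MS}]\label{thm:MS}
Let $(E,\Phi)$ lie over $\cB$. Outside the branch values, $E$ has a canonical flat hermitian metric $h_\infty$, up to scale, for which the eigenlines of $\Phi$ are orthogonal. The normalized harmonic metric of $(E,R\Phi)$ is $h_\infty s_R$, where $s_R-1$ and each of its derivatives decay exponentially in $R$ on compact sets avoiding the branch values. The estimates are locally uniform in $(E,\Phi)$.
\end{theorem}

The metric $h_\infty$ comes from the flat metric on the spectral line bundle twisted by half of the ramification divisor. Its Chern connection is a unitary point $i\tau^{\sfl}\in\bT$. The function $\tau^{\sfl}$ is constant along the orbits $t\mapsto(E,t\Phi)$, and identifies each fiber of $\cM$ with the unitary part of $\bT$. Put
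\[
x^{\sfl}(\zeta;\tau)=\zeta^{-1}Z+i\tau+\zeta\bar Z .
\]
The \emph{semiflat metric} is the hyperk\"ahler metric defined by the forms $\frac12\langle dx^{\sfl},dx^{\sfl}\rangle$ with $\tau=\tau^{\sfl}$.

\section{Trajectory structure}
In this section we fix $b\in\cB$ and prove the linear estimates used later.

\subsection{Weights}
Around each branch value $v$, also called a \emph{turning point}, we remove a small open disk $D_v$ which is round in a local coordinate. Let $C^\circ$ be the remaining compact surface. Put $L^\circ=\pi^{-1}(C^\circ)$ and
\[
\Sigma=\{(p,q)\in L^\circ\times_{C^\circ}L^\circ : p\neq q\}.
\]
A 1-form $\alpha$ on $L^\circ$ gives the 1-form $\alpha_\Sigma=\alpha_q-\alpha_p$ on $\Sigma$. For an angle $\phi$ we set $\alpha_\phi=\Re(e^{-i\phi}\lambda)$ and $\xi_\phi=\Re(e^{-i\phi}Z)$.

\begin{lemma}\label{lem:morse}
If the disks are small, every $\alpha=\alpha_\phi$ has the following properties.
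\begin{enumerate}
\item The form $\alpha_\Sigma$ has no zeros, and its primitive on $\partial\Sigma$ is a Morse function.
\item In suitable coordinates $(s,r)$ on $\Sigma$ with $r\geq0$, we have $\alpha_\Sigma=d(s^2-r)$ near each minimum of this function, and $\alpha_\Sigma=d(r-s^2)$ near each maximum.
\item Over $\partial D_v$, the number of minima plus the number of boundary circles of $L^\circ$ is $K^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The holomorphic form $\lambda_q-\lambda_p$ has no zeros on $\Sigma$. Let $z$ be the coordinate on $D_v$. A component of $\pi^{-1}(D_v)$ of degree $k$ has a coordinate $t$ with $z=t^k$ and $\lambda=(y_0+y_1t+\cdots)dz$. Since $L$ is smooth, $y_1\neq0$ if $k>1$, and different components have different $y_0$.

Pairs $(p,q)$ in one component form $k-1$ circles. On each, the leading term of the primitive is the real part of a nonzero multiple of $t^{k+1}$. This gives $k^2-1$ minima. For $p,q$ in different components, of degrees $k$ and $k'$, the leading term is the real part of a nonzero multiple of $z$. This gives $kk'$ minima, and 1 and 3 follow. In both cases the derivative in $|z|$ is negative at the minima and positive at the maxima, which gives 2.
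\end{proof}

Consider closed real 1-forms on $L^\circ$ with zero periods on $\partial L^\circ$. Each has a class $[\alpha]\in H^1(L,\bR)$. In this space, let $\cU$ be a $C^\infty$-neighborhood of the circle $\{\alpha_\phi\}$ on which Lemma~\ref{lem:morse} holds uniformly. For $b'$ near $b$, the covering $L^\circ\to C^\circ$ is unchanged, and the forms $\alpha_\phi$ of $b'$ belong to $\cU$.

Choose a linear map $x\mapsto\beta_x$ from $H^1(L,\bC)$ to closed representatives, real for real $x$, and vanishing near $\pi^{-1}(\overline{D_v})$ for all $v$. On the bundle $\cE=\pi_*\kappa$ over $C^\circ$, put $d_x=\pi_*(d+\beta_x)$. Translating $x$ by $2\pi iH^1(L,\bZ)$ amounts to a diagonal unitary gauge transformation. All constructions below commute with these transformations.

A \emph{weight} for $x$ is a form $T\alpha$ with $T\geq1$, $\alpha\in\cU$ and $\Re x=T[\alpha]$. It determines, up to scale, a metric on $\kappa$ for which the flat sections $e$ of $d+\beta_x$ satisfy $d\log|e|=-T\alpha$. An $\End\cE$-valued form $A$ consists of a scalar form $A^{\diag}$ on $L^\circ$ and a $\Hom(\kappa_p,\kappa_q)$-valued form $A^{\off}$ on $\Sigma$. Parallel transport along a path in $\Sigma$ multiplies norms by $\exp(-T\int\alpha_\Sigma)$. We write $\|A\|$ for the supremum norm, and
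\[
\|A\|^*=\|A^{\diag}\|+T\|A^{\off}\|.
\]
Both norms are submultiplicative up to a constant. From now on $T$ is large, and the constants in $\lesssim$ and $O(\cdot)$ do not depend on $x$, $T$ or $\alpha$.

All forms are continuous and have continuous exterior derivatives in the weak sense. Gauge transformations are of class $C^1$. Flat connections of this regularity have local $C^1$ flat frames \cite[Ch.~VI]{Har}. Restriction of a form to the boundary means pullback.

\subsection{Linear estimates}
\begin{lemma}\label{lem:linear}
\begin{enumerate}
\item For each section $\eta$ of $\End\cE$ there is a scalar $\eta_0$ with $\|\eta-\eta_0\|\lesssim\|d_x\eta\|$.
\item On $\End\cE$-valued 2-forms $F$ with $\int\tr F=0$, there is a linear operator $H$ such that $d_xHF=F$, $HF|_{\partial C^\circ}=0$ and $\|HF\|\lesssim\|F\|$.
\end{enumerate}
The same statements hold for $d_x+A$ if $\|A\|$ is small.
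\end{lemma}
\begin{proof}
Take the vector field $2s\partial_s-r\partial_r$ near each minimum on $\partial\Sigma$, and $-s\partial_s+2r\partial_r$ near each maximum. By a partition of unity, extend these to a vector field $w$ on $\Sigma$ which is tangent to $\partial\Sigma$ and has $\alpha_\Sigma(w)>0$ away from these critical points. At the critical points $\operatorname{div}w=1$. Hence, for large $T$,
\begin{equation}\label{eq:div}
T\alpha_\Sigma(w)+\operatorname{div}w\geq1/2\quad\text{on }\Sigma.
\end{equation}

1. From each point of $\Sigma$ there is a path of bounded length along which the primitive of $\alpha_\Sigma$ decreases monotonically by a fixed amount $c>0$. Indeed, we can increase $r$ near a minimum, increase $|s|$ near a maximum, and follow $-w$ elsewhere. Integrating $d_x\eta$ along the reversed path gives
\[
\|\eta^{\off}\|\lesssim e^{-cT}\|\eta^{\off}\|+\|d_x\eta\|.
\]
The diagonal part is a function on the connected surface $L^\circ$, for which the claim is clear.

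2. For the diagonal part, solve the Neumann problem $d{*}du=F^{\diag}$ on $L^\circ$ and take ${*}du$. For the off-diagonal part, let $U_t$ push 2-forms forward by the flow of $w$, using parallel transport. Then $\partial_tU_t=-d_x\iota_wU_t$, and $\|U_t\|\leq e^{-t/2}$ by \eqref{eq:div}. So we can take
\[
HF^{\off}=\iota_w\int_0^\infty U_tF^{\off}\,dt.
\]
It restricts to zero on the boundary because $w$ is tangent to it.

For $d_x+A$, the extra term in 1 is absorbed in the left side. In 2 we use a Neumann series, noting that $\tr[A,HF]=0$.
\end{proof}

\subsection{Turning points}
A local system on $C$ is the same as a flat connection on $C^\circ$ with trivial holonomy around each boundary circle. We show that this condition can be met in essentially one way.

\begin{lemma}\label{lem:model}
For each $\phi$ there is a smooth 1-form $A_0$, independent of $x$ and supported near $\partial C^\circ$, such that $d_x+A_0$ has trivial boundary holonomy. For some $\delta>0$, both $A_0$ and $d_xA_0$ are $O(e^{-\delta T})$ for all weights $T\alpha$ with $\alpha$ near $\alpha_\phi$.
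\end{lemma}
\begin{proof}
We treat each component of $\pi^{-1}(D_v)$ of degree $k>1$ separately. Its boundary circle has $k+1$ points $t_j$ at which $e^{-i\phi}y_1t^{k+1}$ is negative real. The primitive of $\alpha_\phi$ is strictly smaller at $t_j$ than at the other points of this component in the same fiber.

The $t_j$ cut the universal cover of the circle into consecutive arcs $J_j$, $j\in\bZ$. Choose vectors $s_j$, $j\in\bZ/(k+1)$, which span $\bC^k$ and sum to zero. Send a flat section $e$ of $\kappa$ to $(-1)^js_j$ over $J_j$. This is consistent with the holonomy $(-1)^{k-1}$.

A general fiber meets $k$ different arcs of the circle. So we obtain flat trivializations of this summand of $\cE$ over the intervals of $\partial D_v$ between the points $\pi(t_j)$. Since $\sum s_j=0$, the two trivializations at $\pi(t_j)$ differ by $1+\mathsf n_j$. Here $\mathsf n_j$ sends $e(t_j)$ to a signed sum of the other $e(t')$ in the fiber, and kills those. By the first paragraph, $\mathsf n_j$ is exponentially small near $\pi(t_j)$.

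On $\partial D_v$ put $A_0=\sum_j\pm\mathsf n_j\,d\chi_j$, where $\chi_j$ rises from $0$ to $1$ near $\pi(t_j)$. We choose the signs so that the transport matches consecutive trivializations. The holonomy is then trivial. Extend $A_0$ to a thin collar by a cutoff.
\end{proof}

For $k=2$, the factors $1+\mathsf n_j$ are the three usual Stokes matrices of a simple turning point.

\begin{lemma}\label{lem:rigid}
Suppose that $d_x+A$ and $d_x+A'$ have trivial boundary holonomy and that $\|A\|^*,\|A'\|^*\leq\epsilon$, with $\epsilon$ small. Then $d_x+A'$ is gauge equivalent to a connection $d_x+A''$ with $\|A''\|\lesssim\epsilon$ and $A''=A$ on $\partial C^\circ$.
\end{lemma}
\begin{proof}
Over $\partial D_v$, mark the minima in $\partial\Sigma$ and one point on each circle of $\partial L^\circ$. For a section $\eta$ of $\End\cE$ on $\partial D_v$, let $\mathrm{ev}(\eta)$ be the list of its values at these $K^2$ points. Integrating from the marked points, upward in the off-diagonal case, gives
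\begin{equation}\label{eq:ev}
\|\eta\|^*\lesssim\|\mathrm{ev}(\eta)\|^*+\|d_x\eta\|^*.
\end{equation}
Both holonomies are trivial, so the solutions of $d_xu=uA-A'u$ on $\partial D_v$ form a space of dimension $K^2$. By \eqref{eq:ev}, $\mathrm{ev}$ is injective on this space, hence bijective. Take the solution with $\mathrm{ev}(u)=\mathrm{ev}(1)$. Then \eqref{eq:ev} gives $\|u-1\|^*+\|d_xu\|^*\lesssim\epsilon$.

Extend $u-1$ to $C^\circ$ by parallel transport in the normal direction. Cut off its diagonal part at a fixed distance from the boundary, and its off-diagonal part at distance $1/T$. The extension satisfies $\|u-1\|+\|d_xu\|\lesssim\epsilon$, and $u^{-1}(d_x+A')u$ is the required connection.
\end{proof}

\section{Non-abelianization charts}
\subsection{Statement}
\begin{definition}
A local system on $C$ is \emph{$\epsilon$-close to $(x,T\alpha)$} if its restriction to $C^\circ$ is isomorphic to $(\cE,d_x+A)$ with $\|A\|^*\leq\epsilon$.

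A \emph{chart at $\phi$} is a holomorphic map
\[
N\colon\{x\in\bT : \Re x=T[\alpha]\text{ for some }\alpha\in\cU_0,\ T>T_0\}\longrightarrow\Loc
\]
such that $N(x)$ is $e^{-\delta T}$-close to $(x,T\alpha)$ for all such $T\alpha$. Here $\cU_0$ is some neighborhood of $\alpha_\phi$ and $\delta>0$. We freely shrink $\cU_0$ and $\delta$ and increase $T_0$.

The chart is \emph{standard} if it is given by $\nabla_x=d_x+A(x)$, where $A(x)$ is holomorphic in $x$, $\|A(x)\|^*\leq e^{-\delta T}$, and $A(x)|_{\partial C^\circ}$ does not depend on $x$.
\end{definition}

Note that a chart at $\phi$ is also a chart at nearby angles, and for nearby $b$.

\begin{theorem}\label{thm:chart}
There is a standard chart at every $\phi$. Every standard chart $N$ has the following properties.
\begin{enumerate}
\item It is locally biholomorphic, and injective on balls of a fixed radius. Moreover $N^*\omega_{\Loc}=\frac12\langle dx,dx\rangle+O(e^{-\delta T})$.
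\item If $\nabla_x+\omega$ is flat, $\omega|_{\partial C^\circ}=0$ and $\|\omega\|$ is small, then $\nabla_x+\omega\cong N(x')$ with $|x'-x|\lesssim\|\omega\|$.
\item If $V$ is $\epsilon$-close to $(x,T\alpha)$ and $\epsilon$ is small, then $V\cong N(x')$ with $|x'-x|\lesssim\epsilon+e^{-\delta T}$.
\end{enumerate}
\end{theorem}

The bound required of $\epsilon$ in 3 does not depend on $T$. This is what will allow us to send $\zeta$ to $0$ with $R$ fixed.

\subsection{Proof of Theorem~\ref{thm:chart}: existence part}
Let $A_0$ be as in Lemma~\ref{lem:model}. For later use, we allow more generally any holomorphic family $A_0(x)$ with the following properties. Its boundary restriction is independent of $x$ and has trivial holonomy, and both $A_0$ and its curvature $F_0$ are $O(e^{-\delta T})$.

The boundary holonomy on $\det\cE$ is trivial for both $d_x$ and $d_x+A_0$. So $\int\tr F_0=\int_{\partial C^\circ}\tr A_0$ lies in $2\pi i\bZ$. Being small, it is zero.

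First use only the weights $T\alpha^\flat$ with $\alpha^\flat=\alpha_\phi+\beta_{[\alpha-\alpha_\phi]}$. They agree with $T\alpha_\phi$ near the boundary, so a single vector field $w$ satisfies \eqref{eq:div} for all of them. The operator $H$ defined by this $w$ depends only on $x$, and does so holomorphically. The equation
\[
B=-H\bigl(F_0+[A_0,B]+B\wedge B\bigr)
\]
is a contraction. Iteration from $0$ gives a solution which is holomorphic in $x$ and satisfies
\begin{equation}\label{eq:B}
\|B\|\lesssim\|F_0\|.
\end{equation}
Then $d_x+A_0+B$ is flat and has trivial boundary holonomy. It lies in $\Loc$ by Lemma~\ref{lem:linear}.1.

A general $\alpha\in\cU_0$ differs from $\alpha^\flat$ by the differential of a small function. So its norms differ by a factor at most $e^{\delta'T}$, where $\delta'$ tends to $0$ as $\cU_0$ shrinks. Thus $A=A_0+B$ is a standard chart.

\subsection{Proof of Theorem~\ref{thm:chart}: uniqueness part}
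When $x$ moves by a bounded amount $y$, we move the weight by $\beta_{\Re y}$. This does not change the metric on $\cE$. By the Cauchy estimates, the derivative of $\nabla_x$ in a direction $y\in H^1(L,\bC)$ is
\[
\omega_y=\beta_y+O(e^{-\delta T}|y|),
\]
and the second derivatives are bounded. The forms $\omega_y$ are $\nabla_x$-closed and restrict to zero on $\partial C^\circ$. So they define classes in $H^1(C,\End N(x))$, and
\begin{equation}\label{eq:gram}
\int_{C^\circ}\tr(\omega_y\wedge\omega_{y'})=\langle y,y'\rangle+O(e^{-\delta T}|y||y'|).
\end{equation}
This pairing is nondegenerate, so by \eqref{eq:dim} the map $y\mapsto[\omega_y]$ is an isomorphism. This proves 1, except for injectivity.

Let $u$ be an isomorphism from $\nabla_x$ to $\nabla_{x+y}$, with $y$ small. Then $\nabla_xu=-(\omega_y+O(|y|^2))u$. By Lemma~\ref{lem:linear}.1 we can normalize $u=1+O(|y|)$. Stokes' theorem gives $\int\tr(\nabla_xu\wedge\omega_{y'})=0$ for all $y'$. By \eqref{eq:gram}, $|y|\lesssim|y|^2$, so $y=0$.

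We prove 2 by Newton's method. Let $H$ be the operator of Lemma~\ref{lem:linear} for $\nabla_x$. The form $\omega'=\omega+H(\omega\wedge\omega)$ is $\nabla_x$-closed and restricts to zero on the boundary. Since the $[\omega_y]$ exhaust the cohomology, we can write
\[
\omega'=\omega_y+\nabla_x\eta .
\]
Pairing with the $\omega_{y'}$ gives $|y|\lesssim\|\omega\|$. Hence $\|\nabla_x\eta\|\lesssim\|\omega\|$, and after subtracting a scalar, $\|\eta\|\lesssim\|\omega\|$. Also $\nabla_x\eta$ restricts to zero on the boundary. Therefore
\[
(1+\eta)(\nabla_x+\omega)(1+\eta)^{-1}=\nabla_{x+y}+\omega^{\mathrm{new}},
\]
where $\|\omega^{\mathrm{new}}\|\lesssim\|\omega\|^2$ and $\omega^{\mathrm{new}}|_{\partial C^\circ}=0$. When we repeat this step, the points converge and the gauge transformations converge in $C^1$. This proves 2.

Statement 3 follows from 2 and Lemma~\ref{lem:rigid}.\qed

\section{Wall-crossing factors}
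\subsection{Transition maps}
\begin{definition}
A Laurent series $f=\sum_\mu f_\mu X_\mu$ with vector coefficients is \emph{small at $\phi$} if there are $c,c_1>0$ such that every nonzero term satisfies
\[
\mu\neq0,\qquad\xi_\phi(\mu)\geq c\|\mu\|,\qquad|f_\mu|\leq e^{c_1\|\mu\|}.
\]
\end{definition}

These are exactly the holomorphic functions which are $O(e^{-\delta T})$ on the domain of a chart at $\phi$. Indeed, for such a function Cauchy's formula gives
\begin{equation}\label{eq:cauchy}
|f_\mu|\lesssim e^{T(\xi(\mu)-\delta)}
\end{equation}
for all $\xi$ in a ball around $\xi_\phi$. Letting $T\to\infty$ gives the first two conditions, and fixing $T$ gives the third. The converse follows by summing the series.

The maps $\id+f$ with $f$ small at $\phi$ form a group, by the inverse function theorem. If $N$ is a chart, so is $N\circ(\id+f)$. By Theorem~\ref{thm:chart}, this action on charts is simply transitive. In particular, every chart has properties 1 and 3 of that theorem. A chart for smaller disks is also a chart for larger ones. By transitivity, the set of charts therefore does not depend on the disks.

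A \emph{chart on an arc} is a compatible collection of charts at its points. Two such charts differ by a single Laurent series, which is small at every point of the arc.

\subsection{Canonical charts}
We call $\theta$ \emph{generic} if no $Z(\mu)$ lies in $e^{i\theta}\bR_{>0}$. Let $\iota$ denote the hermitian dual of a local system. On $\bT$ it is $x\mapsto-\bar x$.

\begin{theorem}\label{thm:canonical}
For generic $\theta$ there is a unique chart $N_\theta$ on the open arc $(\theta-\frac\pi2,\theta+\frac\pi2)$. It satisfies $N_\theta^*\omega_{\Loc}=\frac12\langle dx,dx\rangle$ and $N_{\theta+\pi}=\iota N_\theta\iota$. There is $\epsilon_0>0$ for which the following hold, with constants independent of $\theta,\theta'$ and locally uniform in $b$.
\begin{enumerate}
\item $N_\theta$ is a chart at every $\phi$ with $|\phi-\theta|\leq3\epsilon_0$.
\item For generic $\theta<\theta'\leq\theta+2\epsilon_0$, write $N_\theta=N_{\theta'}\circ S(\theta,\theta')$. Then $S(\theta,\theta')-\id$ is small at $\theta$, and its terms have $\theta<\arg Z(\mu)<\theta'$.
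\end{enumerate}
\end{theorem}
\begin{proof}
Cut the circle at finitely many angles $\phi_k$, so that there is a chart $N^k$ on each $[\phi_k,\phi_{k+1}]$. Write $N^{k-1}=N^k\circ(\id+g_k)$, with $g_k$ small at $\phi_k$. Choose $c>0$ such that $\xi_{\phi_k}(\mu)\geq2c\|\mu\|$ on the terms of each $g_k$. The same data serve for nearby $b$.

To lighten the notation take $\theta=0$, and keep only the cuts in $(-\frac\pi2,\frac\pi2)$. We look for series $h_k$ such that the maps $N^k\circ(\id+h_k)$ agree. This means
\begin{equation}\label{eq:birk}
h_k-h_{k-1}=g_k\circ(\id+h_{k-1}).
\end{equation}
Put $s=\tan\phi$ and $s_k=\tan\phi_k$, so that $\xi_\phi/\cos\phi=\Re Z+s\Im Z$. For a large fixed $T$, use the submultiplicative norms
\[
|f|_s=\sum_\mu|f_\mu|\exp\bigl(-T(\Re Z(\mu)+s\Im Z(\mu)-c\|\mu\|)\bigr).
\]
Let $P_+$ keep the terms with $\Im Z(\mu)\geq0$, and let $P_-=1-P_+$. Given series $j_l$, set
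\[
h_k=\sum_{l\leq k}P_+j_l-\sum_{l>k}P_-j_l .
\]
Then $h_k-h_{k-1}=j_k$. Each exponential in $|\cdot|_s$ is monotone in $s$, so $|h_k|_s\leq\sum_l|j_l|_{s_l}$ for $s$ in the $k$-th interval.

Now $g_k\circ(\id+h)=\sum_\mu g_{k,\mu}X_\mu e^{-h(\mu)}$. On the ball $|h|_{s_k}\leq1$, its norm and its Lipschitz constant are at most $\sum_{\mu\neq0}e^{(c_1+2-cT)\|\mu\|}$. Hence $(j_k)\mapsto(g_k\circ(\id+h_{k-1}))$ is a contraction for a value of $T$ independent of $\theta$. Its fixed point solves \eqref{eq:birk}.

By induction on the iteration, the terms of $h_k$ are nonconstant and satisfy $\Re Z(\mu)+s\Im Z(\mu)\geq2c\|\mu\|$ on the $k$-th interval. So $h_k$ is small at each angle of that interval, with uniform constants at $\phi=0$. This proves existence and 1.

A series which is small on the whole open half-circle can only have terms with $Z(\mu)\in e^{i\theta}\bR_{>0}$, so it vanishes. Applied to a transition map, this gives uniqueness. Applied to $N_\theta^*\omega_{\Loc}-\frac12\langle dx,dx\rangle$, it shows that $N_\theta$ is symplectic. If $V$ is close to $(x,T\alpha)$, then $\iota V$ is equally close to $(-\bar x,-T\alpha)$. So uniqueness gives $N_{\theta+\pi}=\iota N_\theta\iota$.

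Finally, $S(\theta,\theta')-\id$ is small on $(\theta'-\frac\pi2,\theta+\frac\pi2)$, which confines $\arg Z(\mu)$ as claimed. Its constants at $\theta$ are uniform by 1.
\end{proof}

\subsection{BPS indices}
By Theorem~\ref{thm:canonical}.2, the classes occurring in the maps $S(\theta,\theta')$ satisfy $|Z(\mu)|\geq c\|\mu\|$. So only finitely many of them have \emph{mass} $|Z(\mu)|$ below a given bound. Hence the one-sided limits $N_{\psi\pm}$ exist at every angle $\psi$, and they satisfy the same uniform estimates. We put $N_\psi=N_{\psi-}$ and write
\begin{equation}\label{eq:jump}
N_\psi=N_{\psi+}\circ(\id+f_\psi),\qquad f_\psi=\sum_{\arg Z(\mu)=\psi}f_\mu X_\mu .
\end{equation}
The nonzero terms satisfy the support property and an exponential bound:
\begin{equation}\label{eq:support}
|Z(\mu)|\geq c\|\mu\|,\qquad|f_\mu|\leq e^{c_1\|\mu\|}.
\end{equation}
For nearby angles $\phi<\phi'$ we have
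\begin{equation}\label{eq:tele}
S(\phi,\phi')=\id+\sum_{\phi\leq\psi<\phi'}f_\psi\circ S(\phi,\psi),
\end{equation}
since below any given mass this is a finite telescoping sum.

The map $\id+f_\psi$ is symplectic, so its formal logarithm is a vector field $\sum n(\mu)X_\mu\mu^\vee$. We define $\Omega$ by the triangular relations
\[
\sum_\mu n(\mu)\,\mu\,X_\mu=\sum_\mu\Omega(\mu)\,\mu\log(1-\sigma(\mu)X_\mu)
\]
on each ray. The choice of $\sigma$ only affects this dictionary. If $b$ is on no wall of marginal stability, the classes on each ray pair to zero. Then $f_\psi=\sum n(\mu)X_\mu\mu^\vee$, and \eqref{eq:jump} is \eqref{eq:K}. In all cases $f_\mu=n(\mu)\mu^\vee$ for the lightest classes. The symmetry $\iota$ gives $n(-\mu)=\overline{n(\mu)}$.

\begin{lemma}\label{lem:M}
We have $0<M(b)<\infty$.
\end{lemma}
\begin{proof}
The first inequality follows from \eqref{eq:support}. All jumps vanish exactly when there is a chart on the whole circle. This condition on $b$ is open, and it is closed by the uniformity in Theorem~\ref{thm:canonical}.1. Suppose it holds somewhere, hence on all of $\cB$.

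In such a chart, the trace of any holonomy is $e^{O(T)}$ on cones around both $\xi_0$ and $-\xi_0$. As in \eqref{eq:cauchy}, it is a Laurent polynomial. We get a generically finite algebraic map from $\bT$ to the character variety; its image contains irreducible points by Proposition~\ref{prop:close} below. By uniqueness, this map is invariant under the monodromy of the family $L_b$. That group is infinite, as it contains nontrivial Picard--Lefschetz transformations \cite{Bar}. This is a contradiction.
\end{proof}

\section{Stokes graphs}
We now identify $N_\theta$ with the map defined by the spectral network. In this section the branch points are simple and have distinct images.

\subsection{Construction by mass filtration}
A \emph{charge} at $z\in C$ is a homology class $a$ of paths in $L$ from $p$ to $q$, where $p,q\in\pi^{-1}(z)$. Put $Z(a)=\int_a\lambda$ and $X_a=\exp(-\int_a\beta_x)$. Charges move continuously with $z$. We assume that no charge at a turning point has $Z(a)\in e^{i\theta}\bR_{>0}$. This excludes countably many $\theta$, and implies that $\theta$ is generic.

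Let $\ell(a)=\sup|\int_a\beta|$. The supremum is over closed real 1-forms $\beta$ on $L$ which vanish near the fibers over the turning points and satisfy $|\beta_q-\beta_p|\leq|\lambda_q-\lambda_p|$ for all $p,q$ in a common fiber. The function $\ell$ is subadditive and lower semicontinuous. Testing with multiples of the $\beta_x$ and of exact forms shows that its sublevel sets are compact, and that it vanishes only on constant paths. Put
\[
\cW=\{a : Z(a)\in e^{i\theta}\bR_{>0},\ \ell(a)\leq|Z(a)|\},\qquad\cW_E=\{a\in\cW : |Z(a)|\leq E\}.
\]
By the assumption on $\theta$, charges in $\cW$ have $p\neq q$ and avoid the turning points. The set $\cW$ is closed under concatenation. It is also closed under motion along the curves on which $e^{-i\theta}(\lambda_q-\lambda_p)$ is positive, which are the preStokes curves of \cite{Kuw}.

A limit of charges in $\cW_E$ either lies in $\cW_E$ or has $Z=\ell=0$. In the second case it is the constant path at a branch point. So near a turning point, $\cW_E$ consists of just the three initial curves. Every component of $\cW_E$ is an analytic arc which ends in the finite set $\{a\in\cW_E : |Z(a)|=E\}$. Hence the image of $\cW_E$ in $C$ is a finite graph.

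We attach piecewise flat coefficients $\nu(a)\in\Hom(\kappa_p,\kappa_q)$ to $\cW_E$. A path crossing an edge of the graph acquires the factor $\exp(\sum\pm\nu(a)X_a)$. The sum is over the charges on that edge, and the sign is that of the crossing. Near the turning points we use the factors of Lemma~\ref{lem:model}.

Let $a\in\cW_E$ lie over any other vertex. The coefficient of $X_a$ in the monodromy around that vertex is
\[
\pm\bigl(\nu_{\mathrm{out}}(a)-\nu_{\mathrm{in}}(a)\bigr)+(\text{a polynomial in coefficients of smaller mass}),
\]
where $\nu_{\mathrm{in}}(a)=0$ if the arc begins at $a$. There are finitely many such $a$. Taking them in order of mass, we find unique values $\nu_{\mathrm{out}}(a)$ for which all these monodromies are trivial modulo mass $\geq E$. By the same induction, $\nu(a)\neq0$ only if $a$ is the charge of a tree of preStokes curves with leaves at turning points.

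Letting $E\to\infty$, we obtain the Stokes graph with its wall-crossing data, as in \cite{GMN3,Kuw}. For a loop $\wp$ in general position, insert the wall factors in the $d_x$-transport along $\wp$ and take the trace. This gives a formal series $F_\theta(\wp)$ in the $X_\gamma$. It is well defined, because walls of mass $\geq E$ contribute only to terms with $\xi_\theta(\gamma)\geq E-c_\wp$, where $c_\wp$ depends only on $\wp$.

\subsection{Comparison}
\begin{theorem}\label{thm:network}
The series $F_\theta(\wp)$ is the Laurent expansion of the trace of the holonomy of $N_\theta(x)$ along $\wp$. In particular, it converges.
\end{theorem}
\begin{proof}
Fix a large $E$, and choose the disks $D_v$ so that they meet only the initial curves of $\cW_E$. Fix a compact arc $I\subset(\theta-\frac\pi2,\theta+\frac\pi2)$ containing $\theta$. For the weight $T\alpha_\phi$, a wall term has size $|X_a|=e^{-T|Z(a)|\cos(\phi-\theta)}$.

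We smear the walls. Replace the factor $\exp(\mathsf n)$ of an edge by $-\mathsf n\,d\chi$, where $\chi$ rises from $0$ to $1$ across a thin strip. The resulting connection is flat outside small disks around the vertices. Near the boundary of such a disk it has the form $u^{-1}d_xu$ up to terms of mass $\geq E$, where $u-1$ is a sum of wall terms. Extend $u-1$ and the remainder over the disk by a cutoff.

If the strips and disks are thin enough, we get a family $A_0(x)$ to which \S4.2 applies at every $\phi\in I$. Its curvature is $O(e^{-(E-1)T\cos(\phi-\theta)})$. Let $N^{E,\phi}$ be the resulting standard chart at $\phi$. By \eqref{eq:B} and Theorem~\ref{thm:chart}.2, two of these charts differ, at a common angle $\phi$, by
\begin{equation}\label{eq:err}
O\bigl(e^{-(E-2)T\cos(\phi-\theta)}\bigr).
\end{equation}
Write $N_\theta=N^{E,\phi}\circ(\id+h^\phi)$. Two smearings are gauge equivalent up to terms of mass $\geq E$. So the terms of $h^\theta$ with $\xi_\theta(\mu)<E-2$ do not depend on $I$.

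Suppose that $\mu$ is such a term. Since $\theta$ is generic, the function
\[
\xi_\phi(\mu)/\cos(\phi-\theta)=\xi_\theta(\mu)+\tan(\phi-\theta)\Im\bigl(e^{-i\theta}Z(\mu)\bigr)
\]
is nonconstant. Move $\phi$ in the direction in which it decreases, until it is negative, and choose $I$ to contain this path. By \eqref{eq:err} and Cauchy's formula, the coefficient of $X_\mu$ in $h^\phi$ stays constant along the path. At the end it is zero, because $h^\phi$ is small at $\phi$. So there is no such term, and $h^\theta=O(e^{-(E-2)T})$ on $\Re x=T\xi_\theta$.

The transport along $\wp$ has norm $O(e^{c_\wp T})$, with $c_\wp$ independent of $E$. Hence the trace for $N_\theta$ differs from the trace for the truncated network by $O(e^{(c_\wp+2-E)T})$. Their coefficients therefore agree when $\xi_\theta(\gamma)<E-2-c_\wp$. Now let $E\to\infty$.
\end{proof}

Thus the maps \eqref{eq:jump} are the jumps of the spectral network, and $\Omega$ is the BPS index in the sense of \cite{GMN3}.

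\section{The Hitchin metric}
In this section $b$ ranges over a compact subset of $\cB$, which we may assume invariant under $S^1\subset\bC^*$. Finitely many choices of disks suffice for this set. The charts and jumps of $Rb$ are those of $b$.

\subsection{Harmonic bundles lie in the charts}
\begin{proposition}\label{prop:close}
There is $\delta>0$ with the following property. Let $R$ be large and let $m\in\cM$ lie over $Rb$. Then, for every $\zeta\in\bC^*$, the connection $\nabla_\zeta(m)$ is $e^{-\delta R}$-close to
\[
\bigl(x^{\sfl}(\zeta;\tau^{\sfl}(m)),\ T\alpha_{\arg\zeta}\bigr),\qquad T=R(|\zeta|+|\zeta|^{-1}).
\]
\end{proposition}
\begin{proof}
Let $D_\infty$ be the Chern connection of $h_\infty$, and let $\Lambda$ be the diagonal form $R(\zeta^{-1}\lambda+\zeta\bar\lambda)$. Then $\Re\Lambda=T\alpha_{\arg\zeta}$. So $D_\infty+\Lambda$ with the metric $h_\infty$ is isomorphic to $d_{x^{\sfl}}$ with the stated weight.

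For $|\zeta|\leq1$, Theorem~\ref{thm:MS} gives
\[
\nabla_\zeta=D_\infty+\Lambda+A,\qquad\|A\|_{C^1}\leq\epsilon,
\]
where $\epsilon$ is exponentially small in $R$ and independent of $\zeta$. The reason is that the Higgs field is exactly diagonal, and the error in its adjoint is multiplied by $\zeta$. For $|\zeta|\geq1$ the same holds after conjugation by $s_R$, which makes the adjoint exactly diagonal.

It remains to gain a factor $1/T$ in $A^{\off}$. Flatness gives $\Lambda_\Sigma\wedge A^{\off}=O(\epsilon)$. Choose a real vector field $w'$ on $\Sigma$ with $(\alpha_{\arg\zeta})_\Sigma(w')=1$, so that $|\Lambda_\Sigma(w')|\geq T$. Put $\eta=-A^{\off}(w')/\Lambda_\Sigma(w')$. Then $\|\eta\|_{C^1}\lesssim\epsilon/T$, and
\[
A^{\off}+\eta\Lambda_\Sigma=\frac{\iota_{w'}(\Lambda_\Sigma\wedge A^{\off})}{\Lambda_\Sigma(w')}=O(\epsilon/T).
\]
The gauge transformation $1+\eta$ therefore replaces $A$ by $A^{\diag}+O(\epsilon/T)$.
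\end{proof}

\subsection{The integral equation}
Let $\Delta_\phi$ be the sector $|\arg\zeta-\phi|<\epsilon_0$. Suppose that $F$ is holomorphic on $\Delta_\psi$ and $|F|\leq\varkappa\,e^{-|\zeta|-|\zeta|^{-1}}$. Put
\[
\cC_\psi F(\zeta)=\frac1{4\pi i}\int_{e^{i\psi}\bR_{>0}}\frac{d\zeta'}{\zeta'}\frac{\zeta'+\zeta}{\zeta'-\zeta}F(\zeta').
\]
Rotating the contour away from $\zeta$ shows that $|\cC_\psi F|\lesssim\varkappa$ off the ray. This function jumps by $F$ when $\zeta$ crosses the ray counterclockwise. Its limits at $0$ and $\infty$ are opposite.

Let $\cC^\phi_\psi F$ be its continuation to $\Delta_\phi$ from the clockwise side of the ray $\phi$. It is again $O(\varkappa)$. For nearby $\phi<\phi'$ we have
\begin{equation}\label{eq:plemelj}
\cC^{\phi'}_\psi F-\cC^\phi_\psi F=\begin{cases}F&\text{if }\phi\leq\psi<\phi',\\0&\text{otherwise.}\end{cases}
\end{equation}
The general form of the Gaiotto--Moore--Neitzke equation is
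\begin{equation}\label{eq:fixed}
x^\phi=x^{\sfl}(\,\cdot\,;\tau)+\sum_\psi\cC_\psi^\phi\bigl[f_\psi(x^\psi)\bigr]\quad\text{on }\Delta_\phi .
\end{equation}
Off the walls of marginal stability, this is \eqref{eq:GMN} for $X(\zeta)=\exp(-x^{\arg\zeta}(\zeta))$.

We keep the jumps $f_\psi$ of $b$ fixed. We let $(Z,\bar Z,\tau)$ be independent complex parameters, within distance $1$ of $(RZ_b,R\bar Z_b,\tau_0)$ for some real $\tau_0$. If $\arg Z_b(\mu)=\psi$, $\zeta\in\Delta_\psi$ and $|y|\leq1$, then
\begin{equation}\label{eq:decay}
|X_\mu(x^{\sfl}+y)|\leq\exp\Bigl(2\|\mu\|-\bigl(R|Z_b(\mu)|\cos(\arg\zeta-\psi)-\|\mu\|\bigr)(|\zeta|+|\zeta|^{-1})\Bigr).
\end{equation}
Consider families of holomorphic functions $y^\phi=x^\phi-x^{\sfl}$ on $\Delta_\phi$, with the supremum norm over $\phi$ and $\zeta$. By \eqref{eq:support} and \eqref{eq:decay}, equation \eqref{eq:fixed} is a contraction on the unit ball when $R$ is large. Its solution is holomorphic in the parameters, and $y$ is exponentially small in $R$.

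Expanding the kernel at $\zeta=0$ gives $x^\phi=\zeta^{-1}Z+x_0+\zeta x_1+O(\zeta^2)$, uniformly in the parameters. Here $x_0=i\tau+y_0$ and $x_1=\bar Z+y_1$, with
\begin{equation}\label{eq:y0}
y_0=\frac1{4\pi i}\sum_\psi\int_{e^{i\psi}\bR_{>0}}f_\psi(x^\psi)\frac{d\zeta}{\zeta},\qquad
y_1=\frac1{2\pi i}\sum_\psi\int_{e^{i\psi}\bR_{>0}}f_\psi(x^\psi)\frac{d\zeta}{\zeta^2}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}
We have just proved statement 1. Let $m$ lie over a point near $Rb$. We continue to use the charts and jumps of $b$, which remain valid at nearby points of $\cB$.

By Proposition~\ref{prop:close} and Theorems~\ref{thm:chart} and~\ref{thm:canonical}, for each $\zeta\in\Delta_\phi$ there is a unique point
\[
x^\phi(\zeta)=x^{\sfl}(\zeta;\tau^{\sfl})+O(e^{-\delta R})\quad\text{with}\quad N_\phi(x^\phi(\zeta))\cong\nabla_\zeta(m).
\]
Since $N_\phi$ is locally biholomorphic, this point is holomorphic in $\zeta$ and smooth in $m$. Local injectivity gives $x^{\phi'}=S(\phi,\phi')(x^\phi)$. By \eqref{eq:tele} and \eqref{eq:plemelj}, the functions
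\[
x^\phi-\zeta^{-1}Z-\zeta\bar Z-\sum_\psi\cC^\phi_\psi[f_\psi(x^\psi)]
\]
glue to a holomorphic function on $\bC^*$. It is bounded, so it is a constant $i\tau(m)=i\tau^{\sfl}+O(e^{-\delta R})$.

This constant is the mean of the limits of $x^\phi-\zeta^{-1}Z-\zeta\bar Z$ at $0$ and $\infty$. It does not depend on the charts used, since transition maps tend to the identity there. The hermitian dual of $\nabla_\zeta$ is $\nabla_{-1/\bar\zeta}$. Hence $x^{\phi+\pi}(-1/\bar\zeta)=-\overline{x^\phi(\zeta)}$, and $\tau(m)$ is real. So $(x^\phi)$ is the solution of \eqref{eq:fixed} with $\tau=\tau(m)$.

For fixed $\zeta$, the imaginary part of that solution is $C^1$-close to a translation as a function of $\tau$. By the implicit function theorem, $\tau(m)$ is smooth. Since $N_\phi$ is symplectic,
\[
\varpi(\zeta)=\tfrac12\langle dx^\phi(\zeta),dx^\phi(\zeta)\rangle .
\]
This is statement 3. Comparing the expansions at $\zeta=0$, we get
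\begin{equation}\label{eq:forms}
\varpi_{-1}=\langle dZ,dx_0\rangle,\qquad\varpi_0=\langle dZ,dx_1\rangle+\tfrac12\langle dx_0,dx_0\rangle .
\end{equation}

It remains to determine $\tau^{\sfl}$ in terms of $\tau$. We claim that
\begin{equation}\label{eq:tau}
x_0^{0,1}=(i\tau^{\sfl})^{0,1},\qquad\text{that is,}\qquad\tau^{\sfl}=\tau+2\Re\bigl(-iy_0^{0,1}\bigr).
\end{equation}
Let $V$ be a tangent vector of type $(0,1)$ on $\cM$. Then $dZ(V)=0$ and $\iota_V\varpi_{-1}=0$. By \eqref{eq:forms}, $dx_0(V)$ pairs to zero with the image of $dZ$, which is the Lagrangian subspace $H^{1,0}(L)$. Hence $dx_0(V)\in H^{1,0}(L)$.

Along an orbit $t\mapsto(E,t\Phi)$, both $L$ and $\tau^{\sfl}$ are constant. So $(x_0-i\tau^{\sfl})^{0,1}$ is a holomorphic function of $t$ on $|t|>R_0$. It is $O(e^{-\delta|t|})$ in all directions, so it vanishes. This proves \eqref{eq:tau}.

The map $\tau\mapsto\tau^{\sfl}$ in \eqref{eq:tau} is $C^1$-close to the identity, so it is a diffeomorphism of the torus. Since $\tau^{\sfl}$ is a coordinate on each fiber of $\cM$, statement 2 follows.\qed

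\subsection{Proof of Theorem~\ref{thm:rate}}
Put $M=M(b)$, which is positive and finite by Lemma~\ref{lem:M}, and put $\varepsilon_R=R^{-1/2}e^{-2RM}$. In \eqref{eq:y0} the contours are the rays themselves, so the cosine in \eqref{eq:decay} equals $1$. The Bessel function $\mathsf K_0$ satisfies
\[
\int_0^\infty e^{-r(s+1/s)}\frac{ds}s=2\mathsf K_0(2r)\sim\sqrt{\pi/r}\;e^{-2r},
\]
and the integral with $ds/s^2$ has the same asymptotics. With \eqref{eq:support}, this gives $y_0,y_1=O(\varepsilon_R)$ on the whole complex parameter domain. By the Cauchy estimates, their first derivatives satisfy the same bound.

Measured by $dZ$ and $d\tau$, the semiflat forms are bounded and nondegenerate uniformly in $R$. By \eqref{eq:forms} and \eqref{eq:tau}, the forms $\varpi_j$ differ from them by $O(\varepsilon_R)$. This proves the upper bound.

For the lower bound we compare the volume forms on the fiber over $Rb$. Since $y$ is exponentially small, we have, together with derivatives in $\tau$,
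\[
y_0=\frac{\mathsf K_0(2RM)}{2\pi i}\sum_{|Z_b(\mu)|=M}n(\mu)e^{-i\tau(\mu)}\mu^\vee+o(\varepsilon_R).
\]
The form $\langle d\tau,\mu^\vee\rangle$ is $\pm d\tau(\mu)$, so the leading term of $\langle d\tau,dy_0\rangle$ vanishes. By \eqref{eq:forms}, the restriction of $\varpi_0$ to the fiber is $-\frac12\langle d\tau,d\tau\rangle+o(\varepsilon_R)$. Its semiflat counterpart is $-\frac12\langle d\tau^{\sfl},d\tau^{\sfl}\rangle$. So the ratio of the volume forms is the Jacobian of \eqref{eq:tau}, up to $o(\varepsilon_R)$.

Let $\|\mu\|_L$ be the $L^2$-norm of the harmonic representative of $\mu^\vee$. Then $(\mu^\vee)^{0,1}(\mu)=\pm\frac i2\|\mu\|_L^2$, with a sign independent of $\mu$. Using $n(-\mu)=\overline{n(\mu)}$, we obtain
\[
\frac{\mathrm{vol}_{\sfl}}{\mathrm{vol}_H}=1\pm\frac{\mathsf K_0(2RM)}{2\pi}\sum_{|Z_b(\mu)|=M}n(\mu)\,\|\mu\|_L^2\,e^{-i\tau(\mu)}+o(\varepsilon_R).
\]
The sum is a nonzero trigonometric polynomial in $\tau$, independent of $R$. This proves the lower bound.\qed

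\end{document}
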